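\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\title{\bf Cousin problems with bounds\\ and\\ extension of holomorphic maps\\ into rationally connected manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction and results}

Let $V$ be a closed submanifold of a Stein manifold $X$, and write $H(X,Y)$ for the set of holomorphic maps from $X$ to a complex manifold $Y$. One wants to know the image of the restriction map
\[ H(X,Y)\to H(V,Y), \]
and how slowly a map on $X$ can grow when it has to reproduce or approximate given data.

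For $Y=\C$ the restriction map is onto by Cartan's theorem. Mityagin and Khenkin \cite{MK} studied extension with bounds and by linear operators. In $\C^N$ the best bounds single out an algebraic property: $V$ has a linearly tame extension operator exactly when it is algebraic (Aytuna \cite{Ay}). Schmitt \cite{Sch} obtains such operators by correcting local extensions with a Cousin problem, in which the loss does not depend on the size of the data.

We treat the nonlinear counterpart, with a projective manifold $Y$ as target. It belongs to the programme of an Oka principle with growth conditions, begun by Griffiths \cite{Gri} and by Cornalba and Griffiths \cite{CG}. Here too the bounds characterize an algebraic property. This time it is rational connectedness of $Y$, which means that any two points lie on a rational curve.

Let $\omega>0$ be the curvature form of an ample line bundle on $Y$, and normalize $d^c$ by $dd^c\log|t|=\delta_0$. The growth of a map $g:\C^N\to Y$ is measured by
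\[ T_g(r)=\int_1^r\frac{ds}{s}\int_{|z|<s}g^*\omega\wedge(dd^c\log|z|)^{N-1}, \]
and its order is $\limsup_{r\to\infty}\log T_g(r)/\log r$. The bound $T_g(r)=O(\log r)$ holds exactly for rational maps (see \cite{GK}). So $Y$ is dominated by a meromorphic map with this bound exactly when it is unirational. Whether all rationally connected manifolds are unirational is a classical open problem, even for Fano manifolds. We show that they are all dominated by maps whose growth is a power of $\log r$.

\begin{theorem}\label{main}
For a connected complex projective manifold $Y$ of dimension $n\ge1$ the following are equivalent:
\begin{enumerate}
\item[1)] $Y$ is rationally connected.
\item[2)] Let $N\ge1$ and $\eps>0$, and let $K\subset\C^N$ be compact and convex. Every holomorphic map from a neighbourhood of $K$ to $Y$ is a uniform limit on $K$ of holomorphic maps $g:\C^N\to Y$ with
\[ T_g(r)=O\big((\log r)^{N+\eps}\big). \]
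\item[3)] For every $\eps>0$ there is a surjective holomorphic map $g:\C^n\to Y$ with $T_g(r)=O((\log r)^{n+\eps})$.
\item[4)] There is a meromorphic map from $\C^n$ to $Y$ of generic rank $n$ and of order less than $2$.
\end{enumerate}
\end{theorem}

\begin{proof}
1)$\Rightarrow$2) is the content of Sections 2 to 6; see Theorem \ref{growth}.

2)$\Rightarrow$3): By Forn{\ae}ss and Stout \cite{FS} there is a locally biholomorphic surjection from the polydisc in $\C^n$ onto $Y$. As $Y$ is compact, the interior of some compact polydisc $K$ is already mapped onto $Y$. A sufficiently good approximation on $K$ is then surjective as well.

3)$\Rightarrow$4) is clear, and 4)$\Rightarrow$1) is the theorem of Campana and Winkelmann \cite{CW1}.
\end{proof}

The theorem applies to every Fano manifold, for instance to every smooth hypersurface of degree at most $n+1$ in $\PP^{n+1}$. For $N=1$ the approximating maps in our proof are rational curves. For the restriction map we obtain:

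\begin{theorem}\label{ext}
Let $Y$ be a rationally connected projective manifold and $V$ a closed analytic subvariety of a Stein manifold $X$. A holomorphic map $f:V\to Y$ extends holomorphically to $X$ if and only if it extends continuously. If this is the case and $X=\C^N$, then for every $\eps>0$ the map $f$ is a locally uniform limit on $V$ of entire maps $g$ with $T_g(r)=O((\log r)^{N+\eps})$.
\end{theorem}

\begin{proof}
Statement 2), without the bound, is the convex approximation property. Forstneri\v c has shown that it implies the Oka property \cite{F1} and the extension property stated here \cite{F2}. For the last assertion apply 2) to an entire extension of $f$ on large balls.
\end{proof}

We comment on earlier work. The Oka property is classical for homogeneous manifolds and, by Gromov \cite{Gro}, for elliptic ones. The latter include the uniformly rational projective manifolds \cite{AKZ}. For arbitrary rationally connected $Y$, Campana and Winkelmann \cite{CW2} constructed dense entire curves. We know of no earlier proof of the converse 1)$\Rightarrow$4) of their theorem in \cite{CW1}.

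Qualitative Oka theory is developing quickly; see the recent preprint \cite{OA} on K3 surfaces. We therefore claim no priority for the Oka property by itself, which we prove on the way. The point of Theorem \ref{main} is the bound. It cannot be deduced from the Oka property, since an abelian variety is Oka and does not satisfy 4).

The proof turns on families of rational curves $F(b,\cdot):\PP^1\to Y$ whose value at $\infty$ does not depend on the parameter $b$. Where the curve variable is large, such a family is nearly constant and can be glued to a constant map. The gluing is a nonlinear Cousin problem, which we solve in Section 2. As in \cite{Sch}, what matters is that the constants do not depend on how complicated the pieces are.

Given $f$ near $K$, we need such a family with $F(b,0)$ close to $f(b)$. Rational curves are available in holomorphic families only locally on $Y$, whereas $f(K)$ may be all of $Y$. Section 3 overcomes this by an elementary construction in $\C^N$. We find discs through the points $b\in K$, depending holomorphically on $b$, whose boundaries all follow one and the same closed curve. In Section 4 the complements of these discs in $\PP^1$ are cut into small cells, and each cell is filled by local families of rational curves. Section 5 deduces approximation on convex sets. In Section 6 we enlarge the domain one coordinate at a time by polynomial shears. Each step raises a radius to a fixed power and multiplies the degree of the curves by a fixed number, and this gives the bound.

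Several devices are taken from elsewhere. Lemma \ref{cousin} is a simple case of the gluing of sprays due to Gromov and Forstneri\v c (see \cite[Chapter 5]{F3}), with the constants recorded. Attaching discs by means of high powers goes back to Poletsky \cite{Po} and to Bu and Schachermayer \cite{BS}. Orthogonal steps, whose errors add up only in the square, are familiar from Nadirashvili \cite{Na}. Compositions of shears are the standard source of Fatou--Bieberbach maps \cite{RR}, and such maps were applied to dominability by Buzzard and Lu \cite{BL}.

In Theorem \ref{ext} the bound concerns the approximating maps. We prove no bound for an exact extension. Two questions remain:
\begin{enumerate}
\item[1)] Let $V\subset\C^N$ be algebraic. Does every null-homotopic regular map from $V$ to a rationally connected manifold have an entire extension of finite order?
\item[2)] Can the exponent $n+\eps$ in Theorem \ref{main} be lowered? Is there a number $\kappa>1$ such that domination with $T_g(r)=O((\log r)^\kappa)$ forces unirationality?
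\end{enumerate}

Throughout, $B_a$ is the open Euclidean ball of radius $a$ about $0$, in the dimension indicated by the context. Further, $\Delta_R$ is the open disc of radius $R$ and $S^1$ is the unit circle.

\section{A nonlinear Cousin problem with bounds}

We first reduce gluing to the additive Cousin problem for bounded functions. Then we solve that problem for the coverings needed later.

\begin{definition}
Let $A,B$ be open subsets of a complex manifold and $C=A\cap B$. The pair $(A,B)$ \emph{splits with constant} $\Lambda\ge1$ if there are linear operators $c\mapsto c_A$ and $c\mapsto c_B$ from $H^\infty(C)$ to $H^\infty(A)$ and $H^\infty(B)$, of norm at most $\Lambda$, such that $c=c_A-c_B$ on $C$.
\end{definition}

These operators act componentwise on vector valued functions, with the same bound.

\begin{lemma}\label{cousin}
Let $(A,B)$ split with constant $\Lambda$, and let $e:C\times B_a\to\C^k$ be holomorphic with $|e|\le\delta$, where $B_a\subset\C^k$. Suppose that $0<a'<a$ and $4\Lambda\delta\le a-a'$. Then there are holomorphic maps $\alpha:A\times B_{a'}\to B_a$ and $\beta:B\times B_{a'}\to B_a$ with
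\[ \beta(x,w)=\alpha(x,w)+e(x,\alpha(x,w))\qquad\text{for }x\in C \]
and $|\alpha-w|,|\beta-w|\le\Lambda\delta$. At points $x$ where all functions $c_B$ vanish we have $\beta(x,w)=w$.
\end{lemma}

\begin{proof}
Fix $w\in B_{a'}$. The map $c\mapsto-e(\cdot,w+c_A)$ takes the closed ball of radius $\delta$ in $H^\infty(C,\C^k)$ into itself. The values of $w+c_A$ have distance at least $\frac34(a-a')$ from $\partial B_a$. By Cauchy's estimate the map has Lipschitz constant at most $4\Lambda\delta/(3(a-a'))\le\frac13$. Its fixed point $c$ is the uniform limit of the iterates of $0$, and so depends holomorphically on $w$. Put $\alpha=w+c_A$ and $\beta=w+c_B$.
\end{proof}

Let $D\subset\C^N$ be a bounded domain. A \emph{moving annulus} over $D$ is a set
\[ \{(b,t(b,\chi)) : b\in D,\ r<|\chi|<r'\}\subset D\times\C, \]
where $t$ is holomorphic near $\overline D\times\{r\le|\chi|\le r'\}$ and injective in $\chi$.

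\begin{lemma}\label{annuli}
Let $D\times\PP^1=A\cup B$ with $A,B$ open and $D\times\{\infty\}\subset B$. Suppose that $A\cap B$ is a finite union of moving annuli with disjoint closures. Suppose also that in every fibre each annulus has one boundary curve in $A$ and the other in $B$. Then $(A,B)$ splits, and $c_B=0$ for $t=\infty$.

For $A=D\times\Delta_R$ and $B=D\times(\PP^1\setminus\overline\Delta_{\theta R})$ with $0<\theta<1$, the constant $\Lambda=\Lambda(\theta)$ depends only on $\theta$.
\end{lemma}

\begin{proof}
Choose a smooth function $\lambda$ which equals $1$ on $A\setminus B$ and $0$ on $B\setminus A$, and which on each annulus is a function of $|\chi|$, constant near both ends. With $m$ denoting area measure, put
\[ v(b,t)=\frac1\pi\int\frac{c(b,s)\,\partial_{\bar s}\lambda(b,s)}{t-s}\,dm(s),\qquad c_A=(1-\lambda)c+v,\qquad c_B=-\lambda c+v. \]
These functions are bounded by a constant times $\sup|c|$. Both $c_A$ and $c_B$ are holomorphic in $t$, and $c_B(b,\infty)=0$.

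On each fibre a splitting with this normalization is unique, by Liouville's theorem. For $b$ near $b_0$ we may therefore replace $\lambda(b,\cdot)$ by $\lambda(b_0,\cdot)$, which shows holomorphy in $b$. The last statement follows by scaling $t$.
\end{proof}

\begin{lemma}\label{convex}
Let $G\subset\C^N$ be a smoothly bounded strongly convex domain, $\ell$ a complex affine function and $s<s'$. Then the pair $A=G\cap\{\Re\ell<s'\}$, $B=G\cap\{\Re\ell>s\}$ splits.
\end{lemma}

\begin{proof}
Take a cut-off function $\lambda$ of $\Re\ell$ as before. On $G$ the equation $\bar\partial v=c\,\bar\partial\lambda$ is solved by a linear operator which is bounded in the supremum norms (Henkin; see \cite{HL}). Use the same formulas for $c_A$ and $c_B$.
\end{proof}

\section{Construction of a family of discs}

In this section $K\subset\C^N$ is compact and convex with $0\in K$. The target manifold plays no role yet.

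Call a polynomial $P(b,t)$ on $\C^N\times\C$ \emph{admissible} if it is monic in $t$, of degree $d\ge1$, and if for every $b\in K$ the value $P(b,0)$ and all critical values of $P(b,\cdot)$ lie in $\Delta_1$. Then there is $\rho<1$ such that, for $b$ near $K$, the branch
\[ \zeta(b,t)=P(b,t)^{1/d}=t+O(1) \]
maps $\{|P(b,\cdot)|>\rho^d\}\cup\{\infty\}$ conformally onto $\{|\zeta|>\rho\}\cup\{\infty\}$. The set $\{|P(b,\cdot)|<1\}$ is a Jordan domain containing $0$, and $\zeta$ parametrizes its boundary by $S^1$.

\begin{proposition}\label{discs}
For every $\eta>0$ there are an admissible polynomial $P$, a polynomial map $\Psi:\C^N\times\C\to\C^N$ and a continuous curve $\gamma:S^1\to K$ such that for all $b\in K$:
\begin{enumerate}
\item[a)] $|\Psi(b,0)-b|<\eta$;
\item[b)] $|\Psi(b,t)-\gamma(\zeta(b,t))|<\eta$ whenever $|P(b,t)|=1$.
\end{enumerate}
\end{proposition}

We need two lemmas. Let $\mathcal A$ be the space of maps $b\mapsto\mu b+v$ with $\mu\in\C$ and $v\in\C^N$, equipped with the Hermitian product of $\C^{N+1}$. The first lemma realizes a finite sequence of steps in $\mathcal A$ by a single family of discs.

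\begin{lemma}\label{realize}
Let $h_1,\dots,h_k$ be polynomials on $\C^N$ with $|h_j|\le\frac12$ on $K$, and let $a_j:(S^1)^{j-1}\to\mathcal A$ be continuous. For $u\in(S^1)^k$ put
\[ \varphi_k(u,b)=b+\sum_{j=1}^k\big(u_j-h_j(b)\big)\,a_j(u_1,\dots,u_{j-1})(b). \]
For every $\eta>0$ there are an admissible $P$, a polynomial map $\Psi$ and a continuous curve $\sigma:S^1\to(S^1)^k$ such that for $b\in K$ we have $|\Psi(b,0)-b|<\eta$ and
\[ |\Psi(b,t)-\varphi_k(\sigma(\zeta(b,t)),b)|<\eta\qquad\text{whenever }|P(b,t)|=1. \]
\end{lemma}

\begin{proof}
We use induction on $k$. For $k=0$ take $P=t$ and $\Psi=b$. Let $P,\Psi,\sigma$ be given for $k$ and $\eta$, and write $a=a_{k+1}$ and $h=h_{k+1}$. We construct data for $k+1$ and $3\eta$.

For $m\ge0$ let $\Phi_m$ be the polynomial part of the expansion of $\zeta^m$ at $t=\infty$. Since $P$ is monic, $\Phi_m$ is a polynomial in $(b,t)$. Cauchy's formula over a curve $|\zeta|=\rho_1$ with $\rho<\rho_1<1$ gives $\zeta^m-\Phi_m=O(\rho_1^m)$, uniformly for $b\in K$ and $|P|=1$. Hence, for each integer $i$, the quotients $\Phi_{i+ld}/P^l$ tend to $\zeta^i$ on this set as $l\to\infty$.

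Now approximate $a\circ\sigma$ by a Laurent polynomial in $\zeta$. We obtain an integer $l$ and a polynomial map $G(b,t)$ with
\[ |G/P^l-a(\sigma(\zeta))(b)|<\eta\qquad\text{for }b\in K,\ |P|=1. \]
For large $M>l$ put
\[ P'=P^M+h,\qquad\Psi'=\Psi+G\,P^{M-l}. \]
The critical values of $P'(b,\cdot)$ are among the numbers $h(b)$ and $v^M+h(b)$, where $v$ is a critical value of $P(b,\cdot)$. Also $P(b,0)^M\to0$ uniformly on $K$. So for large $M$ the polynomial $P'$ is admissible and $|\Psi'(b,0)-b|<3\eta$.

Let $\zeta'$ be the coordinate belonging to $P'$. The set $\{|P'|\ge1\}$ lies in $\{|P|^M\ge\frac12\}$, and thus in the domain of $\zeta$ when $M$ is large. On this set
\[ \zeta=\zeta'\,(1-h/P')^{1/(Md)} \]
with the principal branch, because both sides have the same $Md$-th power and their quotient tends to $1$ at infinity. Hence $\zeta-\zeta'\to0$ uniformly on $\{|P'|=1\}$ as $M\to\infty$. There we also have
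\[ \Psi'=\Psi+(\zeta'^{\,Md}-h)\,G/P^l. \]
In the coordinates $(b,\zeta)$, both $\Psi$ and $G/P^l$ are uniformly continuous near $K\times S^1$. With $\sigma'(\zeta')=(\sigma(\zeta'),\zeta'^{\,Md})$ it follows that
\[ |\Psi'-\varphi_{k+1}(\sigma'(\zeta'),b)|\le\eta+\tfrac32\eta+o(1)<3\eta. \qedhere \]
\end{proof}

In $\varphi_k$ we want the terms $-h_ja_j$ to cancel the dependence on $b$, while the terms $u_ja_j$ have a small sum. For this we choose each $a_j$ orthogonal to the sum accumulated so far. The second lemma says that enough directions remain.

\begin{lemma}\label{directions}
Let $\delta>0$, and let $S$ be the unit sphere of $\mathcal A$. There are polynomials $h_1,\dots,h_J$ with $|h_j|\le\frac12$ on $K$, and continuous maps $A_j:S\to\mathcal A$ and $p:S\to K$, such that $A_j(c)\perp c$ and
\[ \Big|\sum_{j=1}^Jh_j(b)A_j(c)(b)-\big(b-p(c)\big)\Big|<\delta\qquad\text{for all }c\in S,\ b\in K. \]
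\end{lemma}

\begin{proof}
First fix $c$, and put $\ell(a)=\langle a,c\rangle$. Let $\iota\in\mathcal A$ be the identity map, and regard vectors of $\C^N$, such as the unit vectors $e_i$, as constant maps. Consider the affine function
\[ q(z)=\ell(\iota-z)=\ell(\iota)-\sum_iz_i\,\ell(e_i). \]
If $q$ has a zero $p\in K$, then $\iota-p\perp c$. We take the single term $h=\frac12$, $A=2(\iota-p)$.

Suppose that $q$ has no zero in $K$. The elements $A_i=\ell(\iota)e_i-\ell(e_i)\iota$ are orthogonal to $c$, and $\sum_ib_iA_i(b)=q(b)\,b$. So
\[ b=\sum_i\frac{b_i}{q(b)}\,A_i(b). \]
We take $p=0$ and approximate $b_i/q(b)$ on the convex set $K$ by polynomials. Constant factors are moved into the $A_i$ to get $|h_i|\le\frac12$.

In both cases the inequality persists for $c'$ near $c$ if each $A_i$ is replaced by its orthogonal projection onto $c'^\perp$. Cover $S$ by finitely many such neighbourhoods, list all their polynomials $h_i$, and weight the corresponding maps and points by a partition of unity. The resulting $p(c)$ lies in $K$ by convexity.
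\end{proof}

\begin{proof}[Proof of Proposition \ref{discs}]
Fix $\delta>0$ and take the data of Lemma \ref{directions}. Let $C_0$ be a bound for all $|A_j|$. Let $\tau>0$ be small, put $\rho_i=(1-\tau)^i$, and choose $L$ with $\rho_L<\delta$.

We define $k=LJ$ steps, arranged in rounds $i=0,\dots,L-1$ of $J$ steps each. We keep track of an element $c\in\mathcal A$, starting from any $c_0$ with $|c_0|=\delta$. The $j$-th step of round $i$ uses the polynomial $h_j$, a new variable $u\in S^1$ and
\[ a=\tau\rho_i\,A_j(c/|c|). \]
It then replaces $c$ by $c+ua$. Thus $c$ and $a$ are continuous functions of the variables introduced earlier, as Lemma \ref{realize} requires.

Since $a\perp c$, each step increases $|c|^2$ by exactly $|a|^2$. Hence, for all values of the variables,
\[ \delta^2\le|c|^2\le\delta^2+JC_0^2\tau^2\sum_i\rho_i^2\le\delta^2+JC_0^2\tau. \]
For small $\tau$ this gives $\delta\le|c|\le2\delta$ throughout.

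During one round $c$ moves by at most $JC_0\tau$. Let $p_i\in K$ be the value of $p(c/|c|)$ at the start of round $i$. By uniform continuity of the $A_j$, for small $\tau$ the sum of the terms $h_ja$ in that round is
\[ \tau\rho_i\,(b-p_i+E_i),\qquad|E_i|\le2\delta\text{ on }K. \]
We have $\sum_{i<L}\tau\rho_i=1-\rho_L$. With the final value of $c$ we therefore obtain
\[ \varphi_k(u,b)=\rho_L\,b+(c-c_0)(b)+\sum_{i<L}\tau\rho_i\,p_i-\sum_{i<L}\tau\rho_iE_i. \]
The point $\Gamma(u)=\sum_{i<L}\tau\rho_ip_i$ lies in $K$, because $K$ is convex and contains $0$. It depends continuously on $u$ and does not depend on $b$. The other terms are bounded on $K$ by $C\delta$, with $C$ depending only on $K$.

Choose $\delta$ with $C\delta<\eta/2$, apply Lemma \ref{realize} with $\eta/2$, and put $\gamma=\Gamma\circ\sigma$.
\end{proof}

\section{Families of rational curves anchored at infinity}

From now on $Y$ is a rationally connected projective manifold of dimension $n$. By a \emph{chart} we mean an identification of a neighbourhood of $\overline B_1\subset\C^n$ with an open subset of $Y$. Rational connectedness enters only through the following known fact.

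\begin{lemma}\label{local}
Every point of $Y$ has a neighbourhood $U$ for which there are a chart $B_1\subset Y$ and a holomorphic map $C:U\times B_1\times\PP^1\to Y$ with
\[ C(y,w,0)=y,\qquad C(y,w,\infty)=w. \]
\end{lemma}

\begin{proof}
By Koll\'ar, Miyaoka and Mori (see \cite[IV.3.9]{Ko}) there is a morphism $\phi:\PP^1\to Y$ such that $\phi(0)$ is the given point and $\phi^*TY$ is ample. Then $H^1(\PP^1,\phi^*TY(-2))=0$. So $\operatorname{Hom}(\PP^1,Y)$ is smooth at $\phi$, and evaluation at $0$ and $\infty$ is a submersion to $Y\times Y$ there \cite[II.3.5]{Ko}. Take a local section of this submersion.
\end{proof}

\begin{definition}
Let $D$ be a bounded convex domain and $B_1\subset Y$ a chart. An \emph{anchored family} over $D$, of \emph{radius} $a\le1$ and \emph{threshold} $\rho\ge1$, is a holomorphic map $F:D\times\PP^1\times B_a\to Y$ with
\[ F(b,\infty,w)=w,\qquad F(b,t,w)\in B_1\quad\text{for }|t|\ge\rho. \]
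Its \emph{degree} is the integer $\int_{\PP^1}F(b,\cdot,w)^*\omega$.
\end{definition}

By the Schwarz lemma an anchored family satisfies, in the chart,
\begin{equation}\label{schwarz}
|F(b,t,w)-w|\le2\rho/|t|\qquad\text{for }|t|\ge\rho.
\end{equation}

\begin{proposition}\label{anchor}
Let $f$ be a holomorphic map from a neighbourhood of a compact convex set $K\subset\C^N$ to $Y$. Then there are anchored families $F$ over neighbourhoods of $K$ for which $F(\cdot,0,0)$ is as close to $f$ on $K$ as we wish.
\end{proposition}

\begin{proof}
We may assume $0\in K$. Choose a bounded convex domain $D\supset K$ and a compact convex neighbourhood $K_2$ of $K_1=\overline D$ near which $f$ is holomorphic.

The bundle $f^*TY$ is trivial near $K_2$. So there is a holomorphic map $f(z,p)$, defined for $z$ near $K_2$ and $p\in B_{2s}\subset\C^n$, which is injective in $p$ and satisfies $f(z,0)=f(z)$. This is the usual local spray over a map from a Stein manifold \cite[Chapter 5]{F3}. By compactness we can take $s<1$ and $\eta>0$ so small that the following holds for every $z_0\in K_1$. The closed ball of radius $5\eta$ about $z_0$ lies in $K_2$, and the compact set
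\begin{equation}\label{small}
\{f(z,p):|z-z_0|\le5\eta,\ |p|\le s\}
\end{equation}
lies in one of the neighbourhoods $U$ of Lemma \ref{local}.

\medskip
\emph{Step 1: the discs.} Apply Proposition \ref{discs} to $K_1$ and $\eta$. On the outer region of each fibre $\{b\}\times\PP^1$ we use the coordinate $\xi=1/\zeta$, so that $\xi=0$ is the point $t=\infty$. Choose $r<1<r'$ so close to $1$ that $\xi$ is a coordinate near $\{|\xi|\le r'\}$ and
\[ |\Psi-\gamma(|\xi|/\xi)|<\eta\qquad\text{for }b\in K_1,\ r\le|\xi|\le r'. \]
Put
\[ A_0=(D\times\PP^1)\setminus\{|\xi|\le r\},\qquad B_0=(D\times\PP^1)\cap\{|\xi|<r'\}. \]
The distance from a convex set is plurisubharmonic. By the maximum principle, $\Psi$ therefore stays within $\eta$ of $K_1$ on $A_0$.

\medskip
\emph{Step 2: cutting the outer region into cells.} Write $\Psi$ in the coordinates $(b,\xi)$ and define
\[ \Psi^\flat(b,\xi)=\begin{cases}\Psi(b,\xi),&r\le|\xi|\le r',\\[2pt] \frac{|\xi|}{r}\,\Psi\big(b,r\xi/|\xi|\big),&|\xi|\le r.\end{cases} \]
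This map is continuous, and holomorphic in $b$ near $K_1$. For $b\in K_1$ it differs by less than $\eta$ from the continuous map
\[ \gamma^\flat(\xi)=\min(1,|\xi|/r)\,\gamma(|\xi|/\xi)\in K_1. \]

Cut the disc $\{|\xi|<r\}$ by a square grid which misses $0$. We get open convex cells $Q_1,\dots,Q_m$, with $0\in Q_1$. Take the grid so fine that $\gamma^\flat$ stays within $\eta$ of a point $z_\nu\in K_1$ on each $\overline Q_\nu$. Put
\[ S=\{|\xi|\le r'\}\setminus\bigcup_\nu Q_\nu. \]
The interior of $S$ is the annulus $r<|\xi|<r'$, and the complement of $S$ has finitely many components.

The map $b\mapsto\Psi^\flat(b,\cdot)$ is holomorphic near $K_1$ with values in the Banach space of maps which are continuous on $S$ and holomorphic in its interior. Approximate it on $K_1$ by a polynomial in $b$, and apply Mergelyan's theorem to the coefficients. This gives maps $G(b,\xi)$, holomorphic near $K_1\times S$, which approximate $\Psi^\flat$ on $K_1\times S$ arbitrarily well.

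By Lemma \ref{annuli} we can write $G-\Psi=c_{A_0}-c_{B_0}$ on $A_0\cap B_0$, with a splitting constant independent of $G$. Choose $G$ so that $|G-\Psi^\flat|<\eta$ on $K_1\times S$ and $|c_{A_0}|,|c_{B_0}|<\eta$. Then $\Psi+c_{A_0}$ and $G+c_{B_0}$ agree on the overlap and define one holomorphic map $\widetilde\Psi$.

Let $\chi_\nu:Q_\nu\to\Delta_1$ be conformal maps with $\chi_1(0)=0$, regarded as functions of $(b,t)$. For $r_1<1$ close to $1$, the map $\widetilde\Psi$ is defined on the whole complement of the sets $\{|\chi_\nu|<r_1\}$ in $D\times\PP^1$. It takes its values in $K_2$, and
\begin{equation}\label{collar}
|\widetilde\Psi(b,0)-b|<2\eta,\qquad|\widetilde\Psi-z_\nu|<5\eta\quad\text{on }\{r_1\le|\chi_\nu|<1\}.
\end{equation}

\medskip
\emph{Step 3: filling the cells.} Let $C_\nu$ be a family from Lemma \ref{local} whose neighbourhood $U$ contains the set \eqref{small} for $z_0=z_\nu$. Fix $r_1<r_2<r_3<r_4<r_5<1$. We cover $D\times\PP^1$ by
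\[ A=\bigcup_\nu\{r_1<|\chi_\nu|<r_5\},\qquad B=B_*\cup\bigcup_\nu\{|\chi_\nu|<r_2\}, \]
where $B_*$ is the complement of the sets $\{|\chi_\nu|\le r_4\}$. This pair splits by Lemma \ref{annuli}.

For a parameter $q=(p,w_1,\dots,w_m)\in B_s\subset\C^{n(m+1)}$ and an integer $M$, define maps into $Y$ by
\begin{align*}
F_A&=C_\nu\big(f(\widetilde\Psi,p),\,w_\nu,\,(r_3/\chi_\nu)^M\big)&&\text{on }\{r_1<|\chi_\nu|<r_5\},\\
F_B&=f(\widetilde\Psi,p)&&\text{on }B_*,\\
F_B&=w_\nu&&\text{on }\{|\chi_\nu|<r_2\}.
\end{align*}
In the last line $w_\nu$ is read in the chart belonging to $C_\nu$. The map $F_A$ is defined because of \eqref{small} and \eqref{collar}.

Let $M\to\infty$. On $\{r_4<|\chi_\nu|<r_5\}$ the last argument of $C_\nu$ tends to $0$, so $F_A\to f(\widetilde\Psi,p)$ uniformly. Since $f(z,\cdot)$ is injective on $B_{2s}$, we can write $F_A=f(\widetilde\Psi,p')$ there, with $p'$ holomorphic and $p'-p\to0$. On $\{r_1<|\chi_\nu|<r_2\}$ that argument tends to $\infty$, so $F_A\to w_\nu$ uniformly. In both cases
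\[ F_A(x,q)=F_B\big(x,q+e(x,q)\big)\qquad\text{for }x\in A\cap B, \]
where $e$ is holomorphic and tends to $0$ uniformly. On the outer annuli $e$ has only a $p$-component, and on the inner ones only a $w_\nu$-component.

The splitting constant does not depend on $M$. For large $M$, Lemma \ref{cousin} gives $\alpha$ and $\beta$ for $q\in B_{s/2}$. Then $F_A(x,\alpha)$ and $F_B(x,\beta)$ define a holomorphic map on $D\times\PP^1\times B_{s/2}$. Let $F(b,t,w)$ be its restriction to $q=(0,w,0,\dots,0)$.

At $t=\infty$ we have $\beta=q$, so $F(b,\infty,w)=w$ in the chart of $C_1$. After shrinking $D$ slightly, continuity provides a threshold. Finally $t=0$ lies in $B_*$, so $F(b,0,0)=f(\widetilde\Psi(b,0),p)$, where $p\to0$ uniformly as $M\to\infty$. By \eqref{collar} this is close to $f(b)$ when $\eta$ is small and $M$ is large.
\end{proof}

\section{Approximation on convex sets}

An anchored family lets us continue a map across a real hyperplane, at the cost of a small error.

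\begin{proposition}\label{cap}
Let $K\subset Q\subset\C^N$ be compact convex sets. Every holomorphic map from a neighbourhood of $K$ to $Y$ is a uniform limit on $K$ of maps holomorphic near $Q$.
\end{proposition}

\begin{proof}
Let $f$ be the given map. Enlarge $K$ to a convex polytope inside the domain of $f$, and enlarge $Q$ so that it contains this polytope. The polytope is the intersection of $Q$ with finitely many half-spaces, and we remove these one at a time. So it suffices to treat $K=Q\cap\{\Re\ell\le0\}$ with $\ell$ complex affine.

Let $F$ be an anchored family over $D\supset K$ as in Proposition \ref{anchor}. By compactness there are $\delta>0$ and a smoothly bounded strongly convex domain $G\supset Q$ with $\overline G\cap\{\Re\ell\le3\delta\}\subset D$. Put
\[ A=G\cap\{\Re\ell<3\delta\},\qquad B=G\cap\{\Re\ell>2\delta\},\qquad t_m(z)=e^{m(\ell(z)-\delta)}. \]
On $A\cap B$ we have $|t_m|\ge e^{m\delta}$. By \eqref{schwarz}, the map $e(z,w)=F(z,t_m(z),w)-w$ tends to $0$ uniformly there as $m\to\infty$.

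Lemmas \ref{cousin} and \ref{convex} give $\alpha$ and $\beta$ such that $F(z,t_m(z),\alpha(z,0))$ on $A$ and $\beta(z,0)$ on $B$ form a holomorphic map $G\to Y$. On $K$ both $t_m$ and $\alpha(\cdot,0)$ tend to $0$. So these maps tend to $F(\cdot,0,0)$ on $K$.
\end{proof}

\section{Entire maps of polylogarithmic growth}

Two lemmas prepare the final construction. The first shows that the degree and the threshold of an anchored family control its growth. Fix the chart, and a bounded potential $\psi$ of $\omega$ on $B_1$.

\begin{lemma}\label{potential}
Let $F$ be an anchored family of degree $d$ and threshold $\rho$, and let $\mu_{b,w}$ be the measure $F(b,\cdot,w)^*\omega$. The function
\[ u(b,t,w)=\psi(w)+\int_\C\log|t-s|\,d\mu_{b,w}(s) \]
satisfies $dd^cu=F^*\omega$ on $D\times\C\times B_a$. Moreover
\[ u(b,t,w)\le(d+C)\log(|t|+2\rho), \]
where $C$ depends only on $\omega$ and the chart.
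\end{lemma}

\begin{proof}
Let $L$ be the line bundle with curvature $\omega$. Since $D\times B_a$ is convex, $F^*L$ is the pull-back of $\mathcal O_{\PP^1}(d)$. A section which vanishes only at $t=\infty$ gives a potential $v$ of $F^*\omega$ on $D\times\C\times B_a$ such that $v-d\log|t|$ is smooth at $t=\infty$.

The restriction of $v-d\log|t|$ to $t=\infty$ differs from $\psi(w)$ by a pluriharmonic function of $(b,w)$, which we subtract from $v$. Then $v-u$ is harmonic in $t$ and tends to $0$ at infinity. Hence $v=u$.

The part $|s|\le2\rho$ of the integral is at most $d\log(|t|+2\rho)$. For $|s|\ge2\rho$, inequality \eqref{schwarz} and Cauchy's estimate show that $\mu_{b,w}$ has density at most $C\rho^2|s|^{-4}$. So the remaining part is at most $C\log(|t|+2\rho)$.
\end{proof}

The second lemma exchanges the curve variable $t$ with one of the parameters $x$. Afterwards $t$ is a parameter, and it may range over a disc as large as we like.

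\begin{lemma}\label{exchange}
Let $F(z,x;t,w)$ be an anchored family over $D\times\Delta_R$, where $R\ge1$, with radius $a$, threshold $\rho$ and degree $d$. Let $0<\theta<1$, $0<r<\theta R$, $R'>0$ and $0<a'<a$. Let $m\ge1$ be an integer such that $\sigma=(\theta R/r)^m$ satisfies
\[ \sigma\ge2\max(R',\rho),\qquad\tau:=4\Lambda(\theta)\rho/\sigma\le(a-a')/4. \]
Then there is an anchored family $F'(z,t;x,w)$ over $D\times\Delta_{R'}$, with curve variable $x$, radius $a'$, threshold $R$ and degree $md$, such that
\begin{equation}\label{shear}
F'(z,t;x,w)=F\big(z,x;\,t+(x/r)^m,\,\alpha\big)\qquad\text{for }|x|<R.
\end{equation}
Here $\alpha$ is holomorphic in all variables and $|\alpha-w|\le\tau$.
\end{lemma}

\begin{proof}
For $\theta R<|x|<R$ and $|t|<R'$ we have $|t+(x/r)^m|\ge\sigma/2\ge\rho$. By \eqref{schwarz}, the map
\[ e=F(z,x;t+(x/r)^m,w)-w \]
is bounded by $4\rho/\sigma$ there. Apply Lemma \ref{cousin} to the last pair in Lemma \ref{annuli}, taken in the variable $x$ over $D\times\Delta_{R'}$. Define $F'$ by \eqref{shear} for $|x|<R$ and by $\beta$ for $|x|>\theta R$. This is an anchored family with threshold $R$.

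To find the degree, fix $z$, take $t=0$ and $w=0$, and choose $R_0$ between $\theta R$ and $R$. On $|x|\le R_0$, the maps $x\mapsto F(z,\lambda x;(x/r)^m,\lambda\alpha)$ with $0\le\lambda\le1$ send the circle $|x|=R_0$ into the contractible chart. On $|x|\ge R_0$, both $F'$ and $F(z,0;(x/r)^m,0)$ take their values in the chart. So these two maps $\PP^1\to Y$ are homotopic, and the degree is $md$.
\end{proof}

\begin{theorem}\label{growth}
Let $K\subset\C^N$ be compact and convex, and let $\eps>0$. Every holomorphic map $f$ from a neighbourhood of $K$ to $Y$ is a uniform limit on $K$ of holomorphic maps $g:\C^N\to Y$ with $T_g(r)=O((\log r)^{N+\eps})$.
\end{theorem}

\begin{proof}
By Proposition \ref{cap} and a dilation we may assume that $K$ is the closed unit polydisc. Proposition \ref{anchor} gives $\delta>0$ and an anchored family $F_{-1}$ over $\Delta_{1+3\delta}^N$, of some radius $a$, with $F_{-1}(\cdot,0,0)$ close to $f$ on $K$.

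Choose an integer $\kappa\ge2$ with $\log8/\log\kappa<\eps$. With a large number $R\ge16$ put
\[ m=8\kappa^{N-1},\qquad R_j=R^{\kappa^j},\qquad a_j=a\big(\tfrac12+2^{-j-2}\big). \]
We read the indices of the coordinates $z_1,\dots,z_N$ modulo $N$. By Lemma \ref{exchange} we construct, for $j\ge0$, anchored families $F_j(z,w)$ of radius $a_j$ with curve variable $z_{j+1}$.

\medskip
\emph{The first $N$ steps.} For $j=0$ apply the lemma to $F_{-1}$ with $x=z_1$ and $R'=1$, and then put $t=0$. For $1\le j<N$ apply it to $F_{j-1}$ with $t=z_j$, $x=z_{j+1}$ and $R'=R_j$. In these steps $x$ ranges over $\Delta_{1+3\delta}$. We take $r=1+\delta$, the inner radius $1+2\delta$ for the overlap, and exponents as large as needed. Put $s_j=1+\delta/2$ for $j<N$.

If $N=1$, then $F_0(\cdot,0)$ is a rational curve, which approximates $f$ by \eqref{shear}, and we are done. So let $N\ge2$.

\medskip
\emph{The later steps.} For $j\ge N$ apply the lemma to $F_{j-1}$ with $t=z_j$ and $x=z_{j+1}$. Now $x$ ranges over the disc of radius $R_{j+1-N}$. We take
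\[ \theta=\tfrac12,\qquad r=R_{j+1-N}^{1/2},\qquad R'=R_j \]
and the fixed exponent $m$. The threshold of $F_{j-1}$ is at most $R_j$, and
\[ \sigma\ge R_{j+1-N}^{m/4}=R_j^2,\qquad\tau\le4\Lambda(\tfrac12)/R_j. \]
So the hypotheses of the lemma hold for all $j\ge N$ if $R$ is large. Put $s_j=R_{j+1-N}^{1/4}$. For $|x|\le s_j$ the shear in \eqref{shear} moves points by at most $R_j^{-2}$.

\medskip
\emph{The limit.} By \eqref{shear} we have, for every $j\ge0$,
\[ F_j=F_{j-1}\circ\Theta_j\quad\text{on }\Delta_{s_j}^N\times B_{a_j},\qquad|\Theta_j-\mathrm{id}|\le\eps_j. \]
For $j=0$, $\mathrm{id}$ stands for $(z,w)\mapsto(z,0,w)$. We can make $\eps_*=\sum_j\eps_j$ as small as we wish, by choosing first $R$ and then the first $N$ exponents large. In particular let $\eps_*<\min(\delta/2,\,a/16,\,1/4)$.

The sequence $(s_j)$ is nondecreasing. Hence $\Theta_i\circ\dots\circ\Theta_j$ is defined and within $\eps_*$ of the identity on $\Delta_{s_i-1}^N\times B_{a/4}$ when $j\ge i\ge N$. For $i=0$ the same holds on $K\times B_{a/4}$.

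By Montel's theorem and a diagonal argument, a subsequence of the maps $F_j(\cdot,0)$ converges locally uniformly to a holomorphic map $g:\C^N\to Y$. For each $i\ge N$ it has the form
\begin{equation}\label{factor}
g=F_{i-1}\circ Z_i\quad\text{on }\Delta_{s_i-1}^N,\qquad|Z_i(z)-(z,0)|\le\eps_*,
\end{equation}
with $Z_i$ holomorphic. The case $i=0$ shows that $g$ is close to $F_{-1}(\cdot,0,0)$ on $K$, and hence to $f$. By Cauchy's estimate it also shows that the derivatives of all $F_j$ are uniformly bounded on $\Delta_{1/2}^N\times B_{a/8}$.

\medskip
\emph{The growth.} In the following, $C$ denotes constants independent of $i$ and $r$. For large $r$ let $i$ be the least index with $s_i-1>r$. Then
\[ \log R_i=4\kappa^N\log s_{i-1}\le C\log r. \]
The family $F_{i-1}$ has degree $d\le Cm^i$ and threshold at most $R_i$. Let $u$ be its potential from Lemma \ref{potential}. By \eqref{factor}, $v=u\circ Z_i$ is a potential of $g^*\omega$ near the ball $|z|\le r$, and there
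\[ v\le Cm^i\log R_i. \]

We also need a lower bound at the origin. Let $t_0$ be the value of the curve variable at $Z_i(0)$, and let $\mu$ be the corresponding measure in Lemma \ref{potential}. By the bound on the derivatives, $\mu$ has uniformly bounded density on $\{|s-t_0|<\frac14\}$. Its total mass is $d$. So
\[ v(0)\ge-C-d\log4. \]

By the Lelong--Jensen formula, $T_g(r)$ is the difference of the mean values of $v$ over the spheres of radii $r$ and $1$. Therefore
\[ T_g(r)\le\sup_{|z|\le r}v-v(0)\le Cm^i\log R_i. \]
Finally $m^i=(\kappa^i)^{N-1+\log8/\log\kappa}$ and $\kappa^i=\log R_i/\log R$. Hence $T_g(r)\le C(\log r)^{N+\eps}$.
\end{proof}

\end{document}
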